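\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,esint,enumerate,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\bP{\mathbb{P}}
\def\cD{\mathcal{D}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\tN{\widetilde{\mathcal{N}}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\pO{\partial\Omega}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[The Stokes system in Lipschitz cylinders]{Weighted $L_{p,q}$-solvability of the Dirichlet problem for the nonstationary Stokes system in Lipschitz cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
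We solve the initial-Dirichlet problem for the nonstationary Stokes system in a bounded Lipschitz cylinder, with lateral data in $L_q(L_p)$, Muckenhoupt weights in time, and nontangential maximal function estimates.
Apart from two endpoint values of $p$, the problem is well posed exactly when both the Dirichlet problem for the stationary Stokes system and the Neumann problem for the Laplacian are solvable in $L_p$.
For tangential data the first condition is enough; in dimensions two and three this gives $2-\varepsilon<p<\infty$.
As an application, we solve the Navier--Stokes equations with scaling critical boundary data in three-dimensional Lipschitz domains, with no flatness assumption.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

This paper is concerned with the initial-Dirichlet problem
\begin{equation}\label{problem}
\left\{
\begin{aligned}
u_t-\Delta u+\nabla\pi=0,\quad \Div u&=0 &&\text{in }\ (0,T)\times\Omega,\\
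u&=g &&\text{on }\ (0,T)\times\pO,\\
u&=0 &&\text{on }\ \{0\}\times\Omega,
\end{aligned}
\right.
\end{equation}
where $T\in(0,\infty]$ and $\Omega\subset\bR^d$, $d\ge2$, is a bounded Lipschitz domain with connected boundary.
The Lipschitz constant may be large, and $g$ has no smoothness in space or in time.
The question is for which $p,q\in(1,\infty)$ there is a unique solution satisfying
\begin{equation}\label{goal}
\|\cN u\|_{L_q(0,T;L_p(\pO))}\le C\|g\|_{L_q(0,T;L_p(\pO))},
\end{equation}
where $\cN$ is the nontangential maximal operator in the spatial variables.

In smooth cylinders, lateral data in Lebesgue spaces were treated by Fabes, Lewis, and Rivi\`ere \cite{FLR}.
In Lipschitz cylinders, Shen \cite{Sh91} solved the problem for $p=q=2$.
For parabolic equations without a pressure, the theory soon went beyond $L_2$: see Brown and Shen \cite{BS92} for three-dimensional systems and \cite{BS93} for the heat equation with mixed norms.
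The same happened for the stationary Stokes system, whose $L_2$ theory \cite{FKV} was extended to $L_p$ in \cite{Sh95,Ki,MW}.
For \eqref{problem} itself, we know of no result in general Lipschitz cylinders with $p\ne2$.
Recent work on the Stokes operator in rough domains \cite{Sh12,GT,GS24,Sh26,Li} gives resolvent estimates and maximal regularity for zero boundary values.
Nonzero boundary values are considered by Bai, Li, and Su \cite{BLS}, who extend the theory of very weak solutions of the Navier--Stokes equations \cite{Am} to domains whose boundary has small Sobolev multiplier norm, for data with a positive fractional derivative in space.
They point out that general Lipschitz domains present essential difficulties.

We show that the range of exponents in \eqref{goal} is determined by two elliptic problems.
Let $p_-<2<p_+$ be the endpoints of the interval of those $p$ for which the stationary Stokes system is solvable in $\Omega$ with Dirichlet data in $L_p$.
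If $g$ is tangential, then \eqref{goal} holds for all $p\in(p_-,p_+)$ and $q\in(1,\infty)$, and an $A_q$ weight in time may be inserted.
If $g$ is only required to have zero flux and $p\neq p_\pm$, then \eqref{goal} holds if and only if $p\in(p_-,p_+)$ and the $L_p$ Neumann problem for the Laplacian is solvable in $\Omega$.
In three dimensions, therefore, every $p\in[2,\infty)$ is admissible for tangential data, whereas no $p>2$ is admissible for general data in all Lipschitz domains.
In each fixed domain, however, some $p>2$ is admissible.
This is what the Navier--Stokes equations require, because the critical relation $2/p+2/q=1$ with $q<\infty$ forces $p>2$.
We do not decide the cases $p=p_\pm$.

The difficulty is that the pressure transmits disturbances instantaneously, so that the usual parabolic localization is not available.
We work instead with the resolvent system, whose parameter $\lambda$ defines a length $|\lambda|^{-1/2}$.
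Below this length the system is a perturbation of the stationary one.
Above it, a solution vanishing on the boundary is close to the gradient of a harmonic function with zero Neumann data, and it inherits a decay estimate from the De Giorgi--Nash theorem.
We prove this by a compactness argument in the manner of Avellaneda and Lin \cite{AL}.
Concentration at the boundary is ruled out by Shen's uniform $L_2$ estimate, localized as in \cite{Sh12}.
The Neumann problem was used earlier to control the pressure in $L_\infty$ estimates \cite{AG,GS24,Sh26}, and the observation that such control is needed only above the length $|\lambda|^{-1/2}$ is due to Geng and Shen \cite{GS24}.

The two regimes together give off-diagonal bounds which are uniform in $\lambda$.
With these we compare the solution at a distance $h$ from the boundary with the stationary solution whose data are averaged over time intervals of length $h^2$.
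The error is summed by Littlewood--Paley theory in time.
This gives a weighted estimate with $q=p$, from which the mixed norms follow by extrapolation, as in \cite{DK,CK}.
The normal part of the data is removed by a harmonic gradient, a classical device (see, for instance, \cite{CJ}).
The necessity of the Neumann condition comes from the high frequency limit; compare \cite[Appendix B]{Sh26}, where the Helmholtz projection plays a similar role.

Notation and the elliptic problems are introduced in Section \ref{sec2}, and the theorems are stated in Section \ref{sec3}.
Section \ref{sec4} collects facts about the resolvent system.
Local estimates are proved in Section \ref{sec5} and off-diagonal estimates in Section \ref{sec6}.
Section \ref{sec7} completes the proofs.
Two lemmas on the stationary system are deferred to the appendix.

\section{Preliminaries}\label{sec2}

\subsection{Basic notation}
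Let $n$ be the outer unit normal, $\sigma$ the surface measure, $p'=p/(p-1)$, and
\[
\delta(x)=\dist(x,\pO),\qquad \Omega_j=\{x\in\Omega:2^{-j-1}<\delta(x)\le2^{-j}\},\quad j\in\bZ.
\]
The open $s$-neighborhood of a set $E$ in $\bR^d$ is $E^s$, and $I_E$ is its indicator function.
Functions are complex valued, the dot product involves no conjugation, and functions on $\Omega$ are extended by zero.
A field $g$ on $\pO$ is \emph{tangential} if $g\cdot n=0$ a.e., and it has \emph{zero flux} if $\int_{\pO}g\cdot n\,d\sigma=0$.
We put $\Pi g=g-n\fint_{\pO}g\cdot n\,d\sigma$.

Near each $\xi\in\pO$ there are coordinates centered at $\xi$ in which $\Omega$ is given by $x_d>\psi(x')$, with $|\nabla\psi|\le M$.
In these coordinates let
\[
Z_\rho=\{|x'|<\rho,\ |x_d|<2(M+1)\rho\},\qquad D_\rho=Z_\rho\cap\Omega,
\]
and fix $K_0=K_0(M)$ such that $Z_{8\rho}\subset B_{K_0\rho}(\xi)$.
A radius is called \emph{small} if it is below a threshold, depending only on $\Omega$, which ensures that all sets in question lie in one chart.
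For small $\rho$, the sets $D_\rho$ and $D_{2\rho}\setminus\overline{D_\rho}$ are dilates of Lipschitz domains whose character is controlled by $d$ and $M$.
Constants $C$ may depend on $\Omega$ and on the exponents, but never on $\lambda$ or on the radii.

\subsection{Weights and function spaces}
We write $\|\cdot\|_p$ for the norm of $L_p(\pO)$.
For $u$ defined on $U\subset\bR^d$ and $g$ defined on $\pO$, we use the normalized norms
\[
[u]_{p,U,R}=R^{-d/p}\|u\|_{L_p(U)},\qquad [g]_{p,R}=R^{-(d-1)/p}\|g\|_p.
\]
A weight $w$ on $\bR$ belongs to $A_q$ if
$[w]_{A_q}=\sup_J(\fint_Jw)(\fint_Jw^{1-q'})^{q-1}<\infty$, where $J$ runs over bounded intervals.
The space $L_{p,q,w}$ of functions on $(0,T)\times\pO$ has the norm
\[
\|g\|_{L_{p,q,w}}=\Big(\int_0^T\|g(t,\cdot)\|_p^q\,w(t)\,dt\Big)^{1/q},
\]
and we omit $w$ when $w\equiv1$.

For $\xi\in\pO$ let $\Gamma(\xi)=\{x\in\Omega:|x-\xi|<a_0\delta(x)\}$, where $a_0=a_0(M)$ is large, and set
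\[
\cN u(\xi)=\sup_{x\in\Gamma(\xi)}|u(x)|,\qquad
\tN u(\xi)=\sup_{x\in\Gamma(\xi)}\fint_{B_{\delta(x)/2}(x)}|u|.
\]
Other apertures give equivalent $L_p$ norms.
We need the standard inequalities
\begin{equation}\label{emb}
\|u\|_{L_{\hat p}(\Omega)}\le C\|\cN u\|_p,\quad \hat p:=\frac{pd}{d-1},
\qquad
\int_{\{\delta<h\}}|u|^2\,dx\le Ch\|\cN u\|_2^2 .
\end{equation}
Finally, $\cM$ is the Hardy--Littlewood maximal operator on $\pO$, $\cM_ag=(\cM|g|^a)^{1/a}$, and $\cM^t$ is the maximal operator in the time variable.

\subsection{Two elliptic problems}\label{sec2.3}
If $g\in L_2(\pO)$ has zero flux, then the system $-\Delta u+\nabla\pi=0$, $\Div u=0$ has a unique solution $u=P_0g$ with $\cN u\in L_2(\pO)$ and nontangential limit $g$.
It is the $H^1$ solution when $g\in H^{1/2}(\pO)$; see \cite{FKV,MW}.
By approximation,
\begin{equation}\label{green}
\int_\Omega P_0g\cdot\nabla\eta\,dx=\int_{\pO}(g\cdot n)\,\eta\,d\sigma,\qquad \eta\in H^1(\Omega).
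\end{equation}
If $f\in L_2(\pO)$ has mean zero, let $H_f\in H^1(\Omega)$ be the harmonic function with Neumann data $f$.
Then $\nabla H_f$ has a nontangential limit whose normal component is $f$; see \cite{JK}.
For $1<p<\infty$ we consider the following properties of $\Omega$:
\begin{align*}
(D)_p:&\quad \|\cN P_0g\|_p\le C\|g\|_p&&\text{for all $g\in L_2\cap L_p$ with zero flux},\\
(N)_p:&\quad \|\cN\nabla H_f\|_p\le C\|f\|_p&&\text{for all $f\in L_2\cap L_p$ with mean zero}.
\end{align*}
By interpolation applied to $P_0\Pi$, the exponents for which $(D)_p$ holds form an interval.
We denote its endpoints by $p_-\ge1$ and $p_+\le\infty$.
The following facts are known.
\begin{enumerate}[(i)]
\item
Always $p_-<2$. Moreover, $p_+=\infty$ if $d=2,3$, and $p_+>\frac{2(d-1)}{d-3}$ if $d\ge4$ \cite{Sh95,Ki,MW}.
In $C^1$ domains, $p_-=1$ and $p_+=\infty$ \cite{DM}.
\item
$(N)_p$ holds for $1<p<2+\varepsilon(\Omega)$, and for each $p>2$ it fails in some Lipschitz domain \cite{DaK}.
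It holds for all $p$ if $\Omega$ is $C^1$ \cite{FJR} or convex \cite{GS10}.
\end{enumerate}

\section{Main results}\label{sec3}

Since $g$ is only measurable in time, the pressure is in general a distribution, and we eliminate it from the definition.

\begin{definition}\label{def}
A measurable field $u$ on $(0,T)\times\Omega$, extended by zero for $t\le0$, is a \emph{solution} of \eqref{problem} if the following hold.
\begin{enumerate}[(i)]
\item
$\cN u$ is integrable on $(0,T')\times\pO$ for every $T'<T$.
\item
For a.e.\ $t$, $u(t,\cdot)$ is continuous and divergence free in $\Omega$, with nontangential limit $g(t,\cdot)$ a.e.\ on $\pO$.
\item
$\iint u\cdot(\varphi_t+\Delta\varphi)\,dx\,dt=0$ for all divergence free $\varphi\in C_0^\infty((-\infty,T)\times\Omega)$.
\end{enumerate}
\end{definition}

We begin with tangential data.

\begin{theorem}\label{thm1}
Let $T\in(0,\infty]$, $p\in(p_-,p_+)$, $q\in(1,\infty)$, and $w\in A_q$ with $[w]_{A_q}\le K_1$.
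For every tangential $g\in L_{p,q,w}$, problem \eqref{problem} has a unique solution with $\cN u\in L_{p,q,w}$, and
\begin{equation}\label{main}
\|\cN u\|_{L_{p,q,w}}\le C\|g\|_{L_{p,q,w}},
\end{equation}
where $C=C(\Omega,p,q,K_1)$.
\end{theorem}

For general data the Neumann problem enters, and it cannot be avoided.

\begin{theorem}\label{thm2}
Let $p\in(1,\infty)$.
\begin{enumerate}[$(a)$]
\item
If $p\in(p_-,p_+)$ and $(N)_p$ holds, then the conclusion of Theorem \ref{thm1} is valid for all $T$, $q$, $w$ as there and all $g\in L_{p,q,w}$ with zero flux for a.e.\ $t$.
\item
Conversely, let $T=\infty$, $w\equiv1$, and $q\in(1,\infty)$.
Suppose that for every $g\in L_{p,q}$ with zero flux for a.e.\ $t$ there is a unique solution with $\cN u\in L_{p,q}$, and that \eqref{main} holds.
Then $(D)_p$ and $(N)_p$ hold.
\end{enumerate}
\end{theorem}

Combining the two theorems with the facts listed in Section \ref{sec2.3} gives explicit ranges.

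\begin{corollary}\label{cor}
There is $\varepsilon=\varepsilon(\Omega)>0$ such that, for all $q\in(1,\infty)$ and $w\in A_q$, problem \eqref{problem} is uniquely solvable with the estimate \eqref{main} in each of the following cases.
\begin{enumerate}[$(a)$]
\item
The data are tangential, and $2-\varepsilon<p<\infty$ if $d=2,3$, or $2-\varepsilon<p<\frac{2(d-1)}{d-3}+\varepsilon$ if $d\ge4$.
\item
The data have zero flux and $|p-2|<\varepsilon$.
\item
The data have zero flux, and either $\Omega$ is $C^1$ and $1<p<\infty$, or $\Omega$ is convex and $p$ is as in $(a)$.
\end{enumerate}
For every $p>2$ there is a Lipschitz domain in which the conclusion fails for data with zero flux.
\end{corollary}

Our last result concerns the Navier--Stokes equations, in which $\Div(v\otimes v)$ is added to the momentum equation in \eqref{problem}.
Let $\bP$ and $A$ be the Helmholtz projection and the Stokes operator in $L_2(\Omega)$.
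As in the theory of very weak solutions, the problem is understood as the integral equation
\begin{equation}\label{NS}
v(t)=u(t)-\int_0^te^{-(t-s)A}\bP\Div(v\otimes v)(s)\,ds,
\end{equation}
where $u$ is the solution of \eqref{problem}.

\begin{theorem}\label{thm3}
Let $d=3$, $2<p\le8/3$, $2/p+2/q=1$, and $m=3p/2$, so that $3/m+2/q=1$.
Let $g\in L_{p,q}$ have zero flux for a.e.\ $t$.
Assume that $g$ is tangential or that $(N)_p$ holds; the latter is automatic for $p$ close to $2$.
Then \eqref{NS} has a unique solution $v\in L_q(0,T_*;L_m(\Omega))$ for some $T_*\in(0,T]$.
If $\|g\|_{L_{p,q}}\le c(\Omega,p)$, then one can take $T_*=T$.
\end{theorem}

\section{Some auxiliary results}\label{sec4}

From now on, $\lambda$ belongs to $\Sigma=\{|\arg\lambda|<3\pi/4\}\cup\{0\}$, and we consider
\begin{equation}\label{res}
\lambda u-\Delta u+\nabla\pi=0,\qquad\Div u=0 .
\end{equation}
Let $V$ be the space of divergence free fields in $H^1_0(\Omega)$.
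For a bounded functional $G$ on $V$, let $z=\cR_\lambda G\in V$ be defined by
\[
\int_\Omega(\lambda z\cdot\varphi+\nabla z:\nabla\varphi)\,dx=\langle G,\varphi\rangle,\qquad\varphi\in V.
\]
For $F\in L_2(\Omega)$ we have $\cR_\lambda F=(\lambda+A)^{-1}\bP F$ and $\int_\Omega\cR_\lambda G\cdot F=\langle G,\cR_\lambda F\rangle$.
The energy estimates are
\begin{equation}\label{energy}
\begin{gathered}
\|\nabla\cR_\lambda G\|_{L_2(\Omega)}\le C\sup\{|\langle G,\varphi\rangle|:\varphi\in V,\ \|\nabla\varphi\|_{L_2(\Omega)}\le1\},\\
(1+|\lambda|)\|\cR_\lambda F\|_{L_2(\Omega)}+(1+|\lambda|)^{1/2}\|\nabla\cR_\lambda F\|_{L_2(\Omega)}\le C\|F\|_{L_2(\Omega)}.
\end{gathered}
\end{equation}
For $g\in L_2(\pO)$ with zero flux we define
\[
P_\lambda g=P_0g-\lambda\cR_\lambda P_0g .
\]
This field solves \eqref{res}, it is the $H^1$ solution if $g\in H^{1/2}(\pO)$, and
\begin{equation}\label{crude}
\|P_\lambda g\|_{L_2(\Omega)}\le C\|g\|_2,\qquad
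\|\nabla(P_\lambda g-P_0g)\|_{L_2(\Omega)}\le C|\lambda|^{1/2}\|g\|_2 .
\end{equation}

\begin{lemma}\label{interior}
If $u$ solves \eqref{res} in a ball $B_\rho$, then
\[
\sup_{B_{\rho/2}}(|u|+\rho|\nabla u|)\le C(d)\fint_{B_\rho}|u|.
\]
\end{lemma}

\begin{proof}
Let $\rho=1$. The pressure is harmonic, so $(\lambda-\Delta)\Delta u=0$.
For $|\lambda|\le1$ the claim is an interior estimate for this elliptic equation.
For $|\lambda|\ge1$, each derivative of the fundamental solution of $\lambda-\Delta$ is bounded away from the pole, uniformly in $\lambda$.
Representing a cutoff of $\Delta u$ by this fundamental solution and integrating by parts, we get $\sup_{B_{3/4}}|\Delta u|\le C\|u\|_{L_1(B_1)}$.
It remains to apply the interior estimate for Poisson's equation.
\end{proof}

\begin{lemma}\label{diff}
Let $g\in L_2(\pO)$ have zero flux, $z=P_\lambda g-P_0g$, and $h=2^{-j}$. Then
\[
\|\cN(I_{\Omega_j}z)\|_2\le C(1+h^2|\lambda|)h^{1/2}\|\nabla z\|_{L_2(\Omega)}+Ch^2|\lambda|\|g\|_2 .
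\]
\end{lemma}

\begin{proof}
Write $v^\flat(x)=\fint_{B_{\delta(x)/2}(x)}|v|$. By Fubini's theorem,
\begin{equation}\label{fubini}
\|\cN(I_{\Omega_j}v^\flat)\|_2^2\le Ch^{-1}\int_{\{\delta<2h\}}|v|^2\,dx .
\end{equation}
The field $z$ solves the stationary system with force $-\lambda P_\lambda g$.
The interior estimate for that system and Lemma \ref{interior} give
\[
|z|\le Cz^\flat+Ch^2|\lambda|(P_\lambda g)^\flat\le C(1+h^2|\lambda|)z^\flat+Ch^2|\lambda|(P_0g)^\flat\quad\text{in }\Omega_j.
\]
Now use \eqref{fubini}, with Hardy's inequality for $z\in V$ and \eqref{emb} for $P_0g$.
\end{proof}

The next theorem is \cite[Theorem 5.5]{Sh12} for $d\ge3$; for $d=2$ see \cite[Theorem 2.3]{GT}.

\begin{theorem}\label{shen}
Let $\diam\Omega=1$, $|\lambda|\ge1$, and let $g\in L_2(\pO)$ have zero flux.
Then \eqref{res} has a unique solution with $\cN u\in L_2(\pO)$ and nontangential limit $g$.
It satisfies $\|\cN u\|_2\le C\|g\|_2$, where $C$ depends only on $d$ and the Lipschitz character of $\Omega$.
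\end{theorem}

Sum the estimate of Lemma \ref{diff} over $j$ and use \eqref{crude}.
We find that $\cN P_\lambda g\in L_2(\pO)$, with a uniform bound for $|\lambda|\le1$, and that $P_\lambda g$ has nontangential limit $g$.
Hence $P_\lambda g$ is the solution in Theorem \ref{shen}, and
\begin{equation}\label{L2}
\|\cN P_\lambda g\|_2\le C\|g\|_2,\qquad\lambda\in\Sigma .
\end{equation}
By dilation, the constant does not depend on the diameter of the domain.

\section{Interior and boundary estimates}\label{sec5}

We call $u$ a \emph{null solution} in an open set $U\subset\bR^d$ if it solves \eqref{res} in $U\cap\Omega$ and its extension by zero belongs to $H^1_{\rm loc}(U)$.
In this section $K\ge1$ is a fixed number on which the constants may depend, $0<R\le\diam\Omega$, and $\xi\in\pO$.

\begin{lemma}\label{local}
Let $E\subset\Omega\cap B_{KR}(\xi)$, and let $u$ be a null solution in $U=E^{R/K}$.
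\begin{enumerate}[$(a)$]
\item
$[\cN(I_Eu)]_{2,R}+[u]_{2,E,R}\le C[u]_{1,U,R}$.
\item
If $|\lambda|R^2\le K$, then $R[\nabla u]_{2,E,R}\le C[u]_{1,U,R}$.
\item
If $|\lambda|R^2\le K$ and $(D)_p$ holds for some $p>2$, then $[\cN(I_Eu)]_{p,R}\le C[u]_{2,U,R}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{interior} and a covering, it suffices to work in a boundary chart, with a small radius $\rho$ comparable to $R$ such that $u$ is a null solution in a neighborhood of $\overline{Z_{8\rho}}$.

For $(a)$, apply \eqref{L2} in the domains $D_s$, square, and integrate over $s\in(\rho,2\rho)$.
Since $u=0$ on $\pO\cap Z_{2\rho}$, we obtain $[\cN(I_{D_{c\rho}}u)]_{2,\rho}\le C[u]_{2,D_{2\rho},\rho}$ for some $c=c(M)>0$.
This proves $(a)$ with $[u]_{2,U,R}$ on the right.
By \eqref{emb}, it also shows that the $L_{\hat2}$ average of $u$ over a ball $B$ is controlled by its $L_2$ average over $2B$ whenever $2B\subset U$.
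As is well known, the exponent $2$ on the right of such a reverse H\"older inequality can be lowered to $1$.

Assertion $(b)$ follows from $(a)$ and the boundary Caccioppoli inequality for the stationary system with force $-\lambda u$.

For $(c)$, let $2\le m\le p$, so that $(D)_m$ holds.
Lemma \ref{A2} with $f=-\lambda u$ and $s=2$, together with Lemma \ref{interior}, gives
\[
[\cN(I_{D_{c\rho}}u)]_{m,\rho}+[u]_{\hat m,D_{2\rho},\rho}\le C[u]_{m,D_{8\rho},\rho}
\]
whenever the right side is finite.
We start from $m=2$ and replace $m$ by $\min(\hat m,p)$ and $\rho$ by $\rho/4$ at each step.
The exponent $p$ is reached in finitely many steps.
\end{proof}

The next lemma governs the scales above $|\lambda|^{-1/2}$. It does not use $(D)_p$ for any $p\neq2$.

\begin{lemma}\label{large}
Let $u$ be a null solution in $B_R(\xi)$. If
$K^{-1}\min\{R,(1+|\lambda|)^{-1/2}\}\le\rho\le R$, then
\[
[u]_{2,B_\rho(\xi),\rho}\le C\frac R\rho\,[u]_{2,B_R(\xi),R}.
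\]
\end{lemma}

\begin{proof}
We claim that there are $\kappa\in(0,1/2)$ and $\lambda_*\ge1$ such that
\begin{equation}\label{step}
\int_{B_{\kappa R}(\xi)}|u|^2\le\kappa^{d-2}\int_{B_R(\xi)}|u|^2
\end{equation}
whenever $R$ is small and $|\lambda|R^2\ge\lambda_*$.
The lemma follows by iteration, since only a bounded number of the radii $\kappa^iR\in[\rho,R]$ violate one of these two conditions.

To choose $\kappa$, let $\psi(0)=0$ and $|\nabla\psi|\le M$.
Suppose that $\|v\|_{L_2(B_1)}\le1$, $\Div v=0$ in $B_1$, $v=0$ below the graph of $\psi$, and $v$ is curl free above it.
In the part of a fixed cylinder $Z_c\subset B_1$ above the graph we have $v=\nabla H$, where $H$ is harmonic and has zero Neumann data on the graph in the weak sense.
Flatten the graph and reflect $H$ evenly.
The De Giorgi--Nash theorem and the Caccioppoli inequality give
\[
\int_{B_\kappa}|v|^2\le C_0\kappa^{d-2+2\alpha},
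\]
where $C_0$ and $\alpha>0$ depend only on $d$ and $M$.
Fix $\kappa\in(0,1/2)$ with $C_0\kappa^{2\alpha}<1$.

Suppose that no $\lambda_*$ works.
After rescaling, we obtain graphs $\psi_k$, parameters $|\lambda_k|\to\infty$, and null solutions $u_k$ in $B_1$ with $\int_{B_1}|u_k|^2=1$ and $\int_{B_\kappa}|u_k|^2>\kappa^{d-2}$.
Along a subsequence, $\psi_k\to\psi$ uniformly and $u_k\rightharpoonup v$ in $L_2(B_1)$.
The limit is divergence free in $B_1$ and vanishes below the graph of $\psi$.
It is curl free above the graph, because $\operatorname{curl}u_k=\lambda_k^{-1}\Delta\operatorname{curl}u_k$ tends to zero there in the sense of distributions.
By Lemma \ref{interior}, the convergence is locally uniform away from the graph.
By Lemma \ref{local} $(a)$ and \eqref{emb}, the integral of $|u_k|^2$ over the part of $B_{1/2}$ within distance $h$ of the graph of $\psi_k$ is at most $Ch$.
Therefore $u_k\to v$ strongly in $L_2(B_{1/2})$, and $\int_{B_\kappa}|v|^2\ge\kappa^{d-2}$.
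This contradicts the choice of $\kappa$.
\end{proof}

We next convert boundary data supported in a small ball into a force of finite energy.

\begin{lemma}\label{lift}
Let $(D)_{p_0}$ hold, where $1<p_0\le2$.
There is $c_0\in(0,1)$ such that, with
\begin{equation}\label{r}
r(\lambda)=c_0(1+|\lambda|)^{-1/2},
\end{equation}
the following is true.
Let $\rho\le r(\lambda)$, $B=B_{K_0\rho}(\xi)$, and let $g\in L_2(\pO)$ be tangential and vanish outside $B_\rho(\xi)$.
Then $P_\lambda g=\zeta+\cR_\lambda G$, where $\zeta$ vanishes outside $B$ and, for $p\in\{p_0,2\}$ and $\varphi\in V$,
\[
[\zeta]_{p,B,\rho}\le C[g]_{p,\rho},\qquad
|\langle G,\varphi\rangle|\le C\rho^{d/2-1}[g]_{p,\rho}\|\nabla\varphi\|_{L_2(B)}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{A1} and the Poincar\'e and H\"older inequalities,
\[
\|\lambda\cR_0(I_Bv)\|_{L_p(B)}\le C|\lambda|\rho^2\|v\|_{L_p(B)}\le\tfrac12\|v\|_{L_p(B)},\qquad p\in\{p_0,2\},
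\]
provided that $c_0$ is small.
Hence the equation $v=P_0g-\lambda\cR_0(I_Bv)$ has a solution $v\in L_2(\Omega)$.
It solves \eqref{res} in $\Omega\cap B$ with some pressure $\pi$.
By $(D)_p$ and \eqref{emb},
\begin{equation}\label{vbound}
[v]_{p,B,\rho}\le2[P_0g]_{p,B,\rho}\le C[g]_{p,\rho}.
\end{equation}

Away from $\overline{B_{3\rho/2}(\xi)}$, the zero extension of $P_0g$ is locally in $H^1$.
To see this, approximate $g$ in $L_2$ by Lipschitz data with zero flux supported in $B_{3\rho/2}(\xi)$, and apply Lemma \ref{local} $(b)$ to the differences of the solutions.
Thus $v$ is a null solution in $B\setminus\overline{B_{3\rho/2}(\xi)}$.
Let $Y=D_{4\rho}\setminus\overline{D_{2\rho}}$, and normalize $\pi$ to have mean zero on $Y$.
Lemma \ref{local} $(a)$, $(b)$, the standard $L_2$ estimate of the pressure on $Y$, and \eqref{vbound} yield
\begin{equation}\label{ann}
\rho^{-1}\|v\|_{L_2(Y)}+\|\nabla v\|_{L_2(Y)}+\|\pi\|_{L_2(Y)}\le C\rho^{d/2-1}[g]_{p,\rho}.
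\end{equation}

Take a standard cutoff $\eta\in C_0^\infty(Z_{4\rho})$ equal to $1$ on $Z_{3\rho}$.
By \eqref{green}, $\int_Y\nabla\eta\cdot v=0$.
So there is $b\in H^1_0(Y)$ with $\Div b=\nabla\eta\cdot v$ and $\|\nabla b\|_{L_2(Y)}\le C\rho^{-1}\|v\|_{L_2(Y)}$; see \cite[Section III.3]{Ga}.
Put $\zeta=\eta v-b$. Then
\[
P_\lambda g-\zeta=(P_\lambda g-v)+(1-\eta)v+b\in V,
\]
and this field equals $\cR_\lambda G$, where
\[
G=2(\nabla\eta\cdot\nabla)v+v\Delta\eta-\pi\nabla\eta+(\lambda-\Delta)b .
\]
The required bounds follow from \eqref{vbound}, \eqref{ann}, and the Poincar\'e inequality.
\end{proof}

We record a consequence.
If $g$ is tangential and vanishes outside $B_{r(\lambda)}(\xi)$, then
\begin{equation}\label{quarter}
\|\nabla(P_\lambda g-P_0g)\|_{L_2(\Omega)}\le C|\lambda|^{1/4}\|g\|_2 .
\end{equation}
For $|\lambda|\le1$ this follows from \eqref{crude}.
For $|\lambda|>1$, apply Lemma \ref{lift} with parameter $0$ and $\rho=r(\lambda)$ to write $P_0g=\zeta+\cR_0G$.
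The resolvent identity gives $P_\lambda g-P_0g=\cR_\lambda G-\cR_0G-\lambda\cR_\lambda\zeta$.
By \eqref{energy}, the left side of \eqref{quarter} is then at most $C(\rho^{-1/2}+|\lambda|^{1/2}\rho^{1/2})\|g\|_2$, as claimed.

\section{Off-diagonal estimates}\label{sec6}

Throughout this section we fix $p\in(p_-,p_+)$ and exponents $p_0$, $p_1$ with
\[
p_-<p_0<\min(p,2),\qquad\max(p,2)<p_1<p_+ .
\]
The length $r=r(\lambda)$ is given by \eqref{r}.

\begin{lemma}\label{off}
Let $E\subset\Omega$ and $S\subset\pO$ be nonempty subsets of $B_{KR}(\xi)$, where $\xi\in\pO$ and $\dist(E,S)\ge R$.
Let $g\in L_2(\pO)$ be tangential and vanish outside $S$.
Then $u=P_\lambda g$ and $U=E^{R/2}$ satisfy
\begin{align}
[\cN(I_Eu)]_{2,R}+[u]_{2,U,R}&\le C\min(1,r/R)\,[g]_{2,R},\label{off1}\\
[\cN(I_Eu)]_{2,R}&\le C[g]_{p_0,R},\label{off2}\\
[\cN(I_Eu)]_{p_1,R}&\le C[g]_{2,R},\label{off3}
\end{align}
where $C$ also depends on $K$.
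\end{lemma}

\begin{proof}
Let $\rho=\min\{r,R/(16K_0)\}$, and let $\{\xi_i\}$ be a maximal $\rho$-separated subset of $S$.
Write $g=\sum_ig_i$, where the $g_i$ are restrictions of $g$ to disjoint subsets of the balls $B_\rho(\xi_i)$.
Each $g_i$ is tangential.
Let $\zeta_i$, $G_i$, and $B_i=B_{K_0\rho}(\xi_i)$ be given by Lemma \ref{lift}.
The balls $2B_i$ have bounded overlap and lie in $S^{R/8}$.
In particular, $u=\sum_i\cR_\lambda G_i$ in $U$, and $u$ is a null solution there.

Take $F\in L_2(U\cap\Omega)$ of norm one and set $z=\cR_\lambda F$, which is a null solution in $S^{R/2}$.
We have
\begin{equation}\label{zbound}
\|z\|_{L_2(B_{2KR}(\xi))}\le C\rho^2 .
\end{equation}
If $\rho=r$, this is the second estimate in \eqref{energy}.
Otherwise it follows from the first one and the Poincar\'e inequality on $B_{2KR}(\xi)$.
By Lemma \ref{lift} and Lemma \ref{local} $(b)$, for $s\in\{p_0,2\}$,
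\begin{equation}\label{dual}
\Big|\int_\Omega u\cdot F\Big|=\Big|\sum_i\langle G_i,z\rangle\Big|
\le C\rho^{d/2-2}\sum_i[g_i]_{s,\rho}\|z\|_{L_2(2B_i)}.
\end{equation}

First let $s=2$. From \eqref{emb}, Lemma \ref{local} $(a)$, and \eqref{zbound},
\[
\sum_i\|z\|^2_{L_2(2B_i)}\le C\rho\,\|\cN(I_{S^{R/8}}z)\|_2^2\le C(\rho/R)\rho^4 .
\]
Hence \eqref{dual} is at most $C\rho R^{-1/2}\|g\|_2$, which means that
\begin{equation}\label{ubound}
[u]_{2,U,R}\le C(\rho/R)[g]_{2,R}.
\end{equation}
Together with Lemma \ref{local} $(a)$, this proves \eqref{off1}.

Next let $s=p_0$.
Lemma \ref{large} in $B_{R/2}(\xi_i)$ and \eqref{zbound} give $\|z\|_{L_2(2B_i)}\le C(\rho/R)^{d/2-1}\rho^2$.
There are at most $C(R/\rho)^{d-1}$ indices $i$.
So, by H\"older's inequality, \eqref{dual} is at most
\[
CR^{1-d/2}\sum_i\rho^{d-1}[g_i]_{p_0,\rho}\le CR^{d/2}[g]_{p_0,R}.
\]
Thus $[u]_{2,U,R}\le C[g]_{p_0,R}$, and \eqref{off2} follows from Lemma \ref{local} $(a)$.

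Finally, let $y\in\pO\cap E^{R/8}$ and $\rho\le\tau\le R/4$.
The factor lost in Lemma \ref{large} is exactly the one gained in \eqref{ubound}:
\begin{equation}\label{avg}
[u]_{2,B_\tau(y),\tau}\le C(R/\rho)[u]_{2,U,R}\le C[g]_{2,R}.
\end{equation}
By Lemma \ref{interior}, it follows that $|u(x)|\le C[g]_{2,R}$ for $x\in E$ with $\delta(x)\ge\rho$.
Here we use \eqref{avg} with $\tau=2\delta(x)$ if $\delta(x)<R/8$, and \eqref{ubound} otherwise.
The rest of $E$ is covered by at most $C(R/\rho)^{d-1}$ balls $B_{2\rho}(y)$ with $y$ as above.
For each of them, Lemma \ref{local} $(c)$ and \eqref{avg} with $\tau=4\rho$ give
\[
\|\cN(I_{B_{2\rho}(y)}u)\|_{p_1}^{p_1}\le C\rho^{d-1}[g]_{2,R}^{p_1}.
\]
We sum over the balls.
Since $\cN(I_Eu)$ is supported in a set of measure at most $CR^{d-1}$, we obtain \eqref{off3}.
\end{proof}

For $j,l\in\bZ$ and $\lambda\in\Sigma$ with $4^l/8\le|\lambda|\le6\cdot4^l$, define
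\[
\cT_{j,l}(\lambda)g=
\begin{cases}
I_{\Omega_j}(P_\lambda g-P_0g)&\text{if }l\le j,\\
I_{\Omega_j}P_\lambda g&\text{if }l>j.
\end{cases}
\]

\begin{lemma}\label{form}
There are $a\in(1,\min(p,2))$, $b\in(\max(p,2),\infty)$, and $\varepsilon>0$ such that
\begin{equation}\label{formest}
\int_{\pO}\cN(\cT_{j,l}(\lambda)g)\,\omega\,d\sigma\le C2^{-\varepsilon|j-l|}\int_{\pO}\cM_ag\,\cM_{b'}\omega\,d\sigma
\end{equation}
for all tangential $g\in L_2(\pO)$ and all measurable $\omega\ge0$.
\end{lemma}

\begin{proof}
Write $\cT=\cT_{j,l}(\lambda)$, $h=2^{-j}$, and $\ell=2^{-l}$. Note that $r\le C\ell$.
Consider the pairs $(Q,Q')$ of dyadic cubes in $\bR^d$ of equal side $R$ whose closures are disjoint, while the closures of their parents meet.
The products $Q\times Q'$ partition $\{(x,y):x\ne y\}$.
We keep only the pairs for which $E=Q\cap\Omega_j$ and $S=Q'\cap\pO$ are nonempty.
Then $h/C\le R\le\diam\Omega$, Lemma \ref{off} applies with $K=K(d)$, and
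\[
\cT g=\sum_{(Q,Q')}I_E\cT(I_Sg).
\]

We claim that, for each pair and for tangential $g$ vanishing outside $S$,
\begin{equation}\label{decay}
[\cN(I_E\cT g)]_{2,R}\le C\vartheta^{\frac1{2d+2}}[g]_{2,R},\qquad
\vartheta:=\frac{\min(h,\ell)}{\max(R,\ell)}.
\end{equation}
If $l>j$, this follows from \eqref{off1}.
Let $l\le j$, that is, $h\le\ell$.
Split $g$ into at most $C(1+R/r)^{d-1}\le C(1+R/\ell)^{d-1}$ disjointly supported pieces to which \eqref{quarter} applies.
Lemma \ref{diff} and the Cauchy--Schwarz inequality give
\begin{equation}\label{first}
[\cN(\cT g)]_{2,R}\le C(h/\ell)^{1/2}(1+R/\ell)^{(d-1)/2}[g]_{2,R}.
\end{equation}
This proves \eqref{decay} if $R\le\ell$.
If $R>\ell$, we also estimate $P_\lambda g$ and $P_0g$ separately.
When $h/R$ is small, Lemma \ref{interior}, the Poincar\'e inequality, and Lemma \ref{local} $(b)$ give
\[
\|\cN(I_EP_0g)\|_2^2\le Ch\|\nabla P_0g\|^2_{L_2(E^{R/4})}\le ChR^{-2}\|P_0g\|^2_{L_2(E^{R/2})}.
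\]
Hence $[\cN(I_EP_0g)]_{2,R}\le C(h/R)^{1/2}[g]_{2,R}$ by \eqref{off1}.
When $h/R$ is not small, this bound follows from \eqref{off1} directly.
Using \eqref{off1} for $P_\lambda g$ as well, we arrive at
\begin{equation}\label{second}
[\cN(I_E\cT g)]_{2,R}\le C(\ell/R)^{1/2}[g]_{2,R}.
\end{equation}
The geometric mean of \eqref{first} and \eqref{second} with weights $\frac1{d+1}$ and $\frac d{d+1}$ gives \eqref{decay}.

By \eqref{off2} and \eqref{off3}, the map $g\mapsto\cN(I_E\cT(I_Sg))$ is also bounded, in the normalized norms, from $L_{p_0}$ to $L_2$ and from $L_2$ to $L_{p_1}$.
Compose it with the pointwise projection onto tangential fields, linearize the supremum, and apply the Riesz--Thorin theorem to these two bounds and \eqref{decay}, with positive weights $\theta_0$, $\theta_1$, $\theta_2$ of sum one.
We get
\[
[\cN(I_E\cT(I_Sg))]_{b,R}\le C\vartheta^{2\varepsilon}[I_Sg]_{a,R},
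\]
where $2\varepsilon=\theta_2/(2d+2)$ and
\[
\frac1a=\frac12+\theta_0\Big(\frac1{p_0}-\frac12\Big),\qquad
\frac1b=\frac12-\theta_1\Big(\frac12-\frac1{p_1}\Big).
\]
Choose $\theta_0$ close to $1$ if $p\le2$, and $\theta_1$ close to $1$ if $p>2$.
Then $a$ and $b$ lie in the stated intervals.

Let $J$ be a surface ball of radius $CR$ containing $S$ and the support of $\cN(I_E)$.
By H\"older's inequality,
\[
\int_{\pO}\cN(I_E\cT(I_Sg))\,\omega\,d\sigma
\le C\vartheta^{2\varepsilon}R^{d-1}[I_Jg]_{a,R}[I_J\omega]_{b',R}
\le C\vartheta^{2\varepsilon}\int_J\cM_ag\,\cM_{b'}\omega\,d\sigma .
\]
For fixed $R$ the balls $J$ have bounded overlap.
The sum of $\vartheta^{2\varepsilon}$ over dyadic $R\ge h/C$ is at most $C(1+|j-l|)2^{-2\varepsilon|j-l|}$, and \eqref{formest} follows.
\end{proof}

\section{Proofs of main theorems}\label{sec7}

We first settle uniqueness.

\begin{lemma}\label{unique}
Let $(D)_s$ hold, where $1<s\le2$.
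If $u$ is a solution of \eqref{problem} with $g=0$, and $\cN u\in L_1(0,T';L_s(\pO))$ for all $T'<T$, then $u=0$.
\end{lemma}

\begin{proof}
We convolve in time with a mollifier supported in $(0,\infty)$.
Thus we may assume that $u$ is smooth in $t$ and that, for every $k$, $\|\cN\partial_t^ku(t)\|_s$ is locally bounded in $t$.
By dominated convergence, $\partial_t^ku(t)$ has zero nontangential limit, and in each chart its vertical translates tend to zero in $L_s$ on the boundary.
It solves the stationary system with force $-\partial_t^{k+1}u(t)$.

If $s\le m\le2$ and all $\partial_t^ku(t)$ lie in $L_m(\Omega)$, then Lemma \ref{A2} shows that they lie in $L_{\hat m}(\Omega)$ and that $\tN u(t)\in L_m(\pO)$.
After finitely many steps, $\partial_t^ku(t)\in L_2(\Omega)$ and $\tN u(t)\in L_2(\pO)$, locally uniformly in $t$.

Now $v=u(t)+\cR_0u_t(t)$ solves the homogeneous stationary system.
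Apply \eqref{fubini} and Hardy's inequality to $\cR_0u_t(t)\in V$, and then Lemma \ref{interior} to $v$.
We find that $\cN v\in L_2(\pO)$ and that $v$ has zero nontangential limit.
Hence $v=0$.
Consequently $u(t)\in V$ and $\frac{d}{dt}\|u\|^2_{L_2(\Omega)}=-2\|\nabla u\|^2_{L_2(\Omega)}$.
Since $u=0$ for $t\le0$, the lemma follows.
\end{proof}

Let $\cD$ be the set of finite sums of functions $\chi(t)g_0(\xi)$, where $\chi\in C_0^\infty((0,\infty))$ and $g_0\in L_\infty(\pO)$ has zero flux.
For $g\in\cD$, with Fourier transform $\hat g$ in time, we put
\begin{equation}\label{formula}
u(t,x)=\frac1{2\pi}\int_\bR e^{it\tau}\big(P_{i\tau}\hat g(\tau)\big)(x)\,d\tau .
\end{equation}
The integral converges absolutely by \eqref{crude} and Lemma \ref{interior}.
Equivalently,
\[
u(t)=P_0g(t)-\int_{-\infty}^te^{-(t-s)A}\bP P_0g_t(s)\,ds,
\]
so that $u=0$ for $t\le0$.
Lemma \ref{diff} and \eqref{crude} give $\|\cN(I_{\Omega_j}(u-P_0g)(t))\|_2\le C(g)2^{-j/2}$.
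Therefore $u$ is a solution of \eqref{problem}, and $\sup_t\|\cN u(t)\|_2<\infty$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Functions in $L_q(w\,dt)$ are locally integrable, so uniqueness follows from Lemma \ref{unique} with $s=\min(p,2)$.
For existence, we extend $g$ by zero and assume that $T=\infty$.
It is enough to prove \eqref{main} for tangential $g\in\cD$ and $u$ given by \eqref{formula}.
Indeed, such data are dense, and the properties in Definition \ref{def} are preserved under convergence in the norm $\|\cN\cdot\|_{L_{p,q,w}}$.

We first take $q=p$ and $w\in A_p$, and we compute all norms over $t\in\bR$.
Choose a real $\varphi\in C_0^\infty(\{1/4<|\tau|<4\})$ with $\sum_{l\in\bZ}\varphi(4^{-l}\tau)^2=1$ for $\tau\ne0$.
Define the tangential fields $g_l$ by $\hat g_l=\varphi(4^{-l}\cdot)\hat g$.
The function $\sum_{l\le j}\varphi(4^{-l}\tau)^2$ is the Fourier transform of $\Phi_j(t)=4^j\Phi(4^jt)$ for a fixed Schwartz function $\Phi$.
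In $\bR\times\Omega_j$, formula \eqref{formula} becomes
\[
u=\Phi_j*P_0g+\sum_{l\in\bZ}v_{j,l},\qquad v_{j,l}(t)=\int_\bR k_{j,l}(s)g_l(t-s)\,ds,
\]
where
\[
k_{j,l}(s)=\frac1{2\pi}\int_\bR e^{is\tau}\varphi(4^{-l}\tau)\cT_{j,l}(i\tau)\,d\tau .
\]
It follows that
\begin{equation}\label{split}
\cN u\le C\cM^t(\cN P_0g)+\sum_{\nu\in\bZ}X_\nu,\qquad X_\nu=\Big(\sum_j(\cN v_{j,j+\nu})^2\Big)^{1/2}.
\end{equation}
By Muckenhoupt's theorem in time and $(D)_p$, the norm of the first term is at most $C\|g\|_{L_{p,p,w}}$.

The operator $\cT_{j,l}(\lambda)$ depends holomorphically on $\lambda$.
By Cauchy's formula on the circle $|\lambda-i\tau|=|\tau|/2$, the operators $4^{lk}\partial_\tau^k\cT_{j,l}(i\tau)$, $k=0,1,2$, satisfy \eqref{formest} when $4^{l-1}\le|\tau|\le4^{l+1}$.
Two integrations by parts show that $k_{j,l}(s)$ satisfies \eqref{formest} with the extra factor $4^l(1+4^l|s|)^{-2}$.
Hence, for nonnegative functions $\omega_j$ on $\bR\times\pO$,
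\[
\sum_j\iint(\cN v_{j,j+\nu})\,\omega_j\,d\sigma\,dt
\le C2^{-\varepsilon|\nu|}\sum_j\iint(\cM^t\cM_ag_{j+\nu})(\cM_{b'}\omega_j)\,d\sigma\,dt .
\]
With $w'=w^{1-p'}$, the last sum is at most
\[
\Big\|\Big(\sum_l(\cM^t\cM_ag_l)^2\Big)^{1/2}\Big\|_{L_{p,p,w}}
\Big\|\Big(\sum_j(\cM_{b'}\omega_j)^2\Big)^{1/2}\Big\|_{L_{p',p',w'}}.
\]
We remove $\cM^t$ by the weighted vector-valued maximal inequality \cite{AJ}, applied for fixed $\xi$.
We remove $\cM_a$ and $\cM_{b'}$ by the Fefferman--Stein inequality on $\pO$, applied for fixed $t$.
This is allowed because $a<\min(p,2)$ and $b'<\min(p',2)$.
The weighted Littlewood--Paley inequality \cite{Ku}, again for fixed $\xi$, gives
$\|(\sum_l|g_l|^2)^{1/2}\|_{L_{p,p,w}}\le C\|g\|_{L_{p,p,w}}$.
By duality,
\[
\|X_\nu\|_{L_{p,p,w}}\le C2^{-\varepsilon|\nu|}\|g\|_{L_{p,p,w}}.
\]
Summing in \eqref{split}, we obtain \eqref{main} for $q=p$ and every $w\in A_p$, with a constant that depends on $w$ only through an upper bound for $[w]_{A_p}$.

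Finally, we apply the extrapolation theorem of Rubio de Francia \cite{CMP}, in the form given in \cite[Theorem 2.5]{DK}, to the functions $t\mapsto\|\cN u(t)\|_p$ and $t\mapsto\|g(t)\|_p$.
It yields \eqref{main} for all $q\in(1,\infty)$ and $w\in A_q$, with $C=C(\Omega,p,q,K_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
$(a)$ By $(N)_p$, the map $f\mapsto\nabla H_f$ extends by continuity to all $f\in L_p(\pO)$ with mean zero.
Let $u_1(t)=\nabla H_{g(t)\cdot n}$, and let $g_1$ be its nontangential limit.
The field $u_1$ is a gradient for each $t$, so it satisfies Definition \ref{def} (iii).
Thus it solves \eqref{problem} with data $g_1$, and
\[
\|g_1\|_{L_{p,q,w}}\le\|\cN u_1\|_{L_{p,q,w}}\le C\|g\|_{L_{p,q,w}}.
\]
Since $g-g_1$ is tangential, we may add to $u_1$ the solution with data $g-g_1$ given by Theorem \ref{thm1}.
Uniqueness again follows from Lemma \ref{unique}.

$(b)$ For $g\in\cD$, the solution in the hypothesis is \eqref{formula}.
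If $p\ge2$, this follows from Lemma \ref{unique} with $s=2$.
If $p<2$, the same lemma and part $(a)$ show that \eqref{formula} satisfies $\cN u\in L_{2,q}\subset L_{p,q}$, and we use the assumed uniqueness.

Fix $0\neq\chi\in C_0^\infty((0,\infty))$ and $g_0\in L_\infty(\pO)$ with zero flux.
Apply \eqref{main} to $\chi(\mu t)g_0$, where $\mu>0$, and rescale time.
We find that
\[
u_\mu(t)=\frac1{2\pi}\int_\bR e^{it\tau}\hat\chi(\tau)P_{i\mu\tau}g_0\,d\tau
\]
satisfies $\|\cN u_\mu\|_{L_{p,q}}\le C\|\chi\|_{L_q}\|g_0\|_p$, uniformly in $\mu$.
By the spectral theorem, $\lambda\cR_\lambda$ converges strongly to $0$ as $\lambda\to0$, and to $\bP$ as $|\lambda|\to\infty$.
Moreover, $(I-\bP)P_0g_0=\nabla H_{g_0\cdot n}$ by \eqref{green}.
By Lemma \ref{interior} and dominated convergence, we have the pointwise limits
\[
\lim_{\mu\to0}u_\mu=\chi P_0g_0,\qquad\lim_{\mu\to\infty}u_\mu=\chi\nabla H_{g_0\cdot n}.
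\]
Fatou's lemma gives $\|\cN P_0g_0\|_p+\|\cN\nabla H_{g_0\cdot n}\|_p\le C\|g_0\|_p$.
By density this is $(D)_p$, and the choice $g_0=fn$ gives $(N)_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Since $p_+=\infty$ and $m=\hat p$, Theorems \ref{thm1} and \ref{thm2} together with \eqref{emb} give $\|u\|_{L_q(0,T;L_m(\Omega))}\le C\|g\|_{L_{p,q}}$.

By \cite[Theorem 5.1]{MM}, $\|\varphi\|_{H^{2\theta}(\Omega)}\le C\|A^\theta\varphi\|_{L_2(\Omega)}$ for $0\le\theta<3/4$.
Let $k=(m/2)'$, which lies in $[2,3)$.
The spectral theorem and the Sobolev inequality yield
\[
\|e^{-tA}\bP\|_{L_2\to L_m}\le Ct^{-\frac32(\frac12-\frac1m)},\qquad
\|\nabla e^{-tA}\bP\|_{L_2\to L_k}\le Ct^{-\frac12-\frac32(\frac12-\frac1k)}.
\]
Composing the first operator with the adjoint of the second, we get
\[
\|e^{-tA}\bP\Div\|_{L_{m/2}\to L_m}\le Ct^{-\frac12-\frac3{2m}}=Ct^{-1+\frac1q}.
\]
By the Hardy--Littlewood--Sobolev inequality, the bilinear map in \eqref{NS} is bounded on $L_q(0,T_*;L_m(\Omega))$, with a norm $C_1$ independent of $T_*$.
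The contraction principle gives a solution as soon as $4C_1\|u\|_{L_q(0,T_*;L_m(\Omega))}<1$.
This holds if $T_*$ is small, or if $T_*=T$ and $g$ is small.
Two solutions coincide by the same bilinear estimate, applied successively on finitely many intervals on which both have small norm.
\end{proof}

\section{Appendix}\label{sec8}

The two lemmas below localize the property $(D)_m$.
They concern only the stationary system and do not use Sections \ref{sec4}--\ref{sec7}.
In both, $1<m<\infty$, $\xi\in\pO$, and $\rho$ is small.

\begin{lemma}\label{A1}
Let $(D)_m$ hold and $B=B_\rho(\xi)$.
Let $z\in H^1(\Omega)$ satisfy $-\Delta z+\nabla\pi=G$ and $\Div z=f_0$ in $\Omega$, where $G\in H^{-1}(\Omega)$ and $f_0$ vanishes outside $B$.
Assume that
\[
\|f_0\|_{L_m(B)}\le\Lambda,\qquad|\langle G,\varphi\rangle|\le\Lambda\|\nabla\varphi\|_{L_{m'}(B)}\quad\text{for all }\varphi\in C_0^\infty(\Omega).
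\]
Then $z_0=z-P_0\Pi(z|_{\pO})$ satisfies
\[
\|\tN z_0\|_m+\|z_0\|_{L_{\hat m}(\Omega)}\le C\rho^{1-1/m}\Lambda .
\]
\end{lemma}

\begin{proof}
In the chart at $\xi$, write $\varphi^\dagger(x)=\varphi(x',2\psi(x')-x_d)$, and let $\eta$ be a cutoff equal to $1$ on $2B$.
The formula $\langle\tilde G,\varphi\rangle=\langle G,\eta(\varphi-\varphi^\dagger)\rangle$ defines a compactly supported extension $\tilde G\in H^{-1}(\bR^d)$ of $G$.
It satisfies $|\langle\tilde G,\varphi\rangle|\le C\Lambda\|\nabla\varphi\|_{L_{m'}(B')}$, where $B'=B_{C\rho}(\xi)$.
By the Hahn--Banach theorem, $\tilde G=\Div f_1$, where $f_1$ is supported in $\overline{B'}$ and $\|f_1\|_{L_m}\le C\Lambda$.

Let $W$ be the convolution of $\tilde G$ with the Stokes fundamental matrix, plus $\nabla\Delta^{-1}f_0$.
Then $W\in H^1_{\rm loc}(\bR^d)$, and $z-W$ solves the homogeneous system in $\Omega$.
Therefore
\[
z_0=W-P_0\Pi(W|_{\pO}).
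\]
With $f=|f_0|+|f_1|$, we have
\[
|W(x)|\le C\Psi(x),\qquad\Psi(x):=\int_{B'}\frac{f(y)}{|x-y|^{d-1}}\,dy .
\]
Averaging the kernel over balls shows that $\tN W\le C\Psi$ on $\pO$, and the same bound holds for the trace of $W$.
In view of $(D)_m$ and \eqref{emb}, it remains to show that
\[
\|\Psi\|_m+\|\Psi\|_{L_{\hat m}(\Omega)}\le C\rho^{1-1/m}\Lambda .
\]
Outside $2B'$ this follows from $\Psi(x)\le C\rho^{d/m'}\Lambda|x-\xi|^{1-d}$.
In $2B'$, the second norm is estimated by Young's inequality.
For the first, let $\gamma=\min(1,m-1)/2$. By H\"older's inequality,
\[
\Psi(x)^m\le C\rho^{m-1-\gamma}\int_{B'}f(y)^m|x-y|^{1-d+\gamma}\,dy,\qquad x\in2B',
\]
and we integrate over $\pO\cap2B'$.
\end{proof}

\begin{lemma}\label{A2}
Let $(D)_m$ and $(D)_s$ hold.
Let $u\in H^1_{\rm loc}(D_{8\rho})\cap L_m(D_{8\rho})$ satisfy $-\Delta u+\nabla\pi=f$ and $\Div u=0$ in $D_{8\rho}$, where $f\in L_m(D_{8\rho})$ is locally bounded.
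Assume that $u(\cdot+\tau e_d)\to0$ in $L_s(\pO\cap Z_{4\rho})$ as $\tau\to0^+$.
Then
\[
[\tN(I_{D_{2\rho}}u)]_{m,\rho}+[u]_{\hat m,D_{2\rho},\rho}\le C[u]_{m,D_{8\rho},\rho}+C\rho^2[f]_{m,D_{8\rho},\rho}.
\]
\end{lemma}

\begin{proof}
Let $D=D_{4\rho}$ and $\Lambda=\rho^{-1}\|u\|_{L_m(D_{8\rho})}+\rho\|f\|_{L_m(D_{8\rho})}$.
A subscript $\tau$ denotes translation by $\tau e_d$.
For small $\tau>0$ we have $u_\tau\in H^1(D)\cap L_\infty(D)$ and $\pi_\tau\in L_2(D)$.

Fix a standard bump function $\theta\in C_0^\infty(D)$ at scale $\rho$ with integral one, and normalize $\int\pi_\tau\theta=0$.
Given $\phi\in C_0^\infty(D)$, Bogovski\u{\i}'s operator \cite[Section III.3]{Ga} provides $b\in C_0^\infty(D)$ with
\[
\Div b=\phi-\theta\int_D\phi,\qquad\|\nabla^2b\|_{L_{m'}(D)}\le C\|\nabla\phi\|_{L_{m'}(D)}.
\]
Testing the system with $b$ and using the Poincar\'e inequality, we obtain
\begin{equation}\label{pressure}
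\Big|\int_D\pi_\tau\phi\Big|=\Big|\int_D(u_\tau\cdot\Delta b+f_\tau\cdot b)\Big|\le C\rho\Lambda\|\nabla\phi\|_{L_{m'}(D)}.
\end{equation}
Let $\eta\in C_0^\infty(Z_{4\rho})$ be a standard cutoff equal to $1$ on $Z_{2\rho}$.
Then $z=\eta u_\tau$ satisfies $\Div z=\nabla\eta\cdot u_\tau$ and
\[
-\Delta z+\nabla(\eta\pi_\tau)=\eta f_\tau-2\sum_k\partial_k(u_\tau\partial_k\eta)+u_\tau\Delta\eta+\pi_\tau\nabla\eta .
\]
By \eqref{pressure} and the Poincar\'e inequality, Lemma \ref{A1} applies on $B_{K_0\rho}(\xi)$, with $C\Lambda$ in place of $\Lambda$ and uniformly in $\tau$.
By $(D)_s$ and the assumption on the translates, $P_0\Pi(z|_{\pO})\to0$ locally uniformly in $\Omega$ as $\tau\to0^+$.
Hence $z_0\to\eta u$ locally uniformly, and Fatou's lemma completes the proof.
\end{proof}

\end{document}
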